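\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cW}{\mathcal W}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
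\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Large values of cusp forms]{Large values of cusp forms on arithmetic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a non-compact irreducible arithmetic locally symmetric space of dimension $d$. We show that the spectral function of the cusp forms with eigenvalue at most $T^2$ has supremum of exact order $T^{d+\kappa}$. The integer $\kappa$ is read off from the lower central series of the unipotent radical of a minimal rational parabolic subgroup.

Every orthonormal basis of Maass cusp forms therefore contains a sequence with sup norm $\gg\lambda^{\kappa/4}$, where $\lambda$ is the eigenvalue. We gain a further power of $\lambda$ when the parabolic subgroup stays minimal over $\R$. Thus the large values found by Brumley and Templier on $\GL_n$ occur on general groups, quasi-split or not. For example, H\"ormander's local bound fails globally on Siegel modular varieties of genus at least three and for all split exceptional groups.

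The main step is to prescribe one Fourier coefficient of a cuspidal function high in the cusp, with uniform control of the norm and with no change of level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}\label{sec:main}

This paper is about how large cusp forms become when the locally symmetric space is not compact. On a compact subset of a $d$-dimensional manifold, an $L^2$-normalized Laplace eigenfunction with large eigenvalue $\lambda$ satisfies H\"ormander's bound \cite{Hor}
\begin{equation}\label{=Hor}
|\phi(x)|\ll\lambda^{(d-1)/4}.
\end{equation}
For joint eigenfunctions on a locally symmetric space of rank $r$, Sarnak \cite{Sar} sharpened this to
\begin{equation}\label{=Sar}
|\phi(x)|\ll\lambda^{(d-r)/4}.
\end{equation}
Brumley and Templier \cite{BT} discovered that Hecke--Maass cusp forms on $\GL_n$, $n\geq6$, violate both bounds in the cusp. Their proof uses two special features of $\GL_n$: cusp forms are generic, and Rankin--Selberg theory controls the first Whittaker coefficient. They left open what happens for other groups, see \cite[\S1.2]{BT}. We show unconditionally that the same mechanism operates on every non-compact irreducible arithmetic quotient, and we find its exact strength for the spectral function.

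Let $\bG$ be a connected, adjoint, $\Q$-simple and $\Q$-isotropic group. Let $K$ be a maximal compact subgroup of $G=\bG(\R)$, and let $X=G/K$ have base point $o$, dimension $d$ and rank $r$. Let $\Gamma\subset\bG(\Q)$ be an arithmetic subgroup, not necessarily of congruence type, and put $Y=\Gamma\backslash X$. By Margulis' arithmeticity theorem, this covers all irreducible non-uniform lattices in rank at least two.

Fix an orthonormal basis $(\phi_j)$ of $L^2_{\rm cusp}(Y)$ consisting of joint eigenfunctions of the invariant differential operators, with Laplace eigenvalues $\lambda_j$. For congruence $\Gamma$ it may be a basis of Hecke--Maass forms. The \emph{cuspidal spectral function} is
\begin{equation}
e_T(x)=\sum_{\lambda_j\leq T^2}|\phi_j(x)|^2.
\end{equation}

Let $\bP=\bM\bU$ be a minimal parabolic $\Q$-subgroup. The height of relative roots defines a grading $\fg=\bigoplus_i\fg_i$ of the rational Lie algebra, with $\fu=\bigoplus_{i\geq1}\fg_i$. We set
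\begin{equation}
N=\dim\bU,\qquad \kappa=\sum_{i\geq1}(i-1)\dim\fg_i .
\end{equation}
Thus $\kappa=0$ exactly when $\bU$ is abelian. In what follows $T$ is sufficiently large, and implied constants may depend on $Y$.

\begin{maintheorem}[see \S\ref{sec:PfA}]\label{thm:A}
We have $\ \sup_{x\in Y}e_T(x)\asymp T^{d+\kappa}$.
\end{maintheorem}

In particular $\|\phi_j\|_\infty\ll\lambda_j^{(d+\kappa)/4}$ for all $j$. To state the lower bounds for individual forms, let $W$ be the Weyl group of $X$, and let $r_+\geq1$ be the number of even integers among the $r$ degrees of its basic invariants.

\begin{maintheorem}[see \S\ref{sec:PfA} and \S\ref{sec:turn}]\label{thm:B}\hfill
\begin{enumerate}
\item\label{it:B1} There is $j$ with $\lambda_j\leq T^2$ such that
\[
\|\phi_j\|_q\gg T^{\kappa/2-(\kappa+N)/q}\qquad(2\leq q\leq\infty).
\]
\item\label{it:B2} If $\bP$ remains minimal over $\R$, there is $j$ with $\lambda_j\leq T^2$ such that
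\[
\|\phi_j\|_\infty\gg T^{\kappa/2+r_+/6}.
\]
\end{enumerate}
\end{maintheorem}

The hypothesis of \ref{it:B2} holds if $\bG$ is quasi-split, and also if its rational and real ranks agree.

Both theorems rest on a statement about Fourier coefficients. Put $U=\bU(\R)$ and $\Gamma_U=\Gamma\cap U$. Through the Killing form, an element $f\in\fg_{-1}\otimes\R$ defines a character $\psi_f(\exp Z)=e^{2\pi i\langle f,Z\rangle}$ of $U$. If $\psi_f$ is trivial on $\Gamma_U$, a function $F$ on $Y$ has the Fourier coefficient
\begin{equation}
F^f(x)=\int_{\Gamma_U\backslash U}F(ux)\,\psi_f(u)^{-1}\,du,
\end{equation}
where $du$ is the invariant probability measure. Let $a_T\in G$ be the element acting on $\fg_i$ by $T^i$. Fix a compact neighbourhood $\Omega$ of $1$ in $\bM(\R)$ and put
\begin{equation}
X_T=Ua_T\Omega\,o.
\end{equation}
Let $\cW_T(f)$ be the space of smooth functions $w$ on $X$ that are supported in $X_T$ and satisfy $w(ux)=\psi_f(u)w(x)$. Their norms are taken on $\Gamma_U\backslash X$.

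\begin{maintheorem}[see \S\ref{sec:PfC}]\label{thm:C}
Every non-empty Zariski open subset of $\fg_{-1}\otimes\R$ contains an element $f$, with $\psi_f$ trivial on $\Gamma_U$, that has the following property. For all large $T$ and all $w\in\cW_T(f)$ there is a cuspidal function $F\in C_c^\infty(Y)$ with
\[
F^f=w\ \text{ on }X_T\qquad\text{and}\qquad\|F\|_2\ll\|w\|_2 .
\]
The implied constant does not depend on $T$ or $w$.
\end{maintheorem}

Here is how $\kappa$ arises. On $X_T$ the character $\psi_f$ oscillates with frequency about $T$. By Theorem \ref{thm:C}, the cusp forms of eigenvalue $O(T^2)$ therefore put total mass $\gg T^{d-N}$ on $\Gamma_U\backslash X_T$. This region has volume only about $T^{-\kappa-N}$.

\subsection{Classes of groups and further results}

For a split simple group over $\Q$, Theorem \ref{thm:B} shows that \eqref{=Sar} fails globally when the Coxeter number is at least $5$, and that \eqref{=Hor} fails globally when it is at least $6$. The following table lists exponents of $\lambda$ in some examples. The groups in the last two rows are not quasi-split.
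\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{lccccc}
group & $d$ & $\kappa$ & in \eqref{=Hor} & lower bound & upper bound\\ \hline
split $G_2$ & $8$ & $10$ & $7/4$ & $8/3$ & $9/2$\\
$\Sp_6$ & $12$ & $13$ & $11/4$ & $7/2$ & $25/4$\\
split $E_8$ & $128$ & $1120$ & $127/4$ & $842/3$ & $312$\\
$\SO(n,3)$, $n\geq6$ & $3n$ & $3n+1$ & $(3n-1)/4$ & $(3n+2)/4$ & $(6n+1)/4$\\
$E_{7(-25)}$ & $54$ & $62$ & $53/4$ & $63/4$ & $29$
\end{tabular}
\end{center}
Theorem \ref{thm:A} also shows that the Sobolev embedding for cuspidal functions is governed by $d+\kappa$ rather than by $d$, see Corollary \ref{cor:Sob}.

Theorem \ref{thm:B} produces a sequence of large forms and makes no assertion about every form. We also do not determine the largest possible exponent for an individual form. It lies between $\kappa/4$ and $(d+\kappa)/4$, and for split simple groups the ratio of these two numbers tends to $1$ with the rank.

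\subsection{Related works}

On the modular surface, Sarnak \cite{Sar} obtained $\|\phi\|_\infty\gg\lambda^{1/12-\varepsilon}$ from the turning point of the $K$-Bessel function. Templier \cite{Tem} developed the passage from large Whittaker functions to large automorphic forms.

The closest work to ours is \cite{BT}. Its Theorem 1.1 gives $\|\phi\|_\infty\gg\lambda^{\kappa/4-\varepsilon}$ for every Hecke--Maass cusp form on $\GL_n$ with sufficiently regular spectral parameter. For $n=3$ and self-dual parameter the exponent is improved there to $3/8-\varepsilon$. For other split groups, \cite{BT} gives a conditional bound for the local Whittaker function, and points to the conjecture of Lapid and Mao \cite{LM} for the missing global normalization. We need neither that conjecture nor uniqueness of Whittaker models. For $\GL_n$ with $n\geq4$, Theorem \ref{thm:B}\ref{it:B2} exceeds the exponent of \cite{BT} by $\lfloor n/2\rfloor/12$, along a subsequence. Our \S\ref{sec:turn} follows the view taken in \cite{BT} that extra growth comes from caustics of the Toda system.

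In the other direction, Blomer, Harcos and Maga \cite{BHM} proved the bound $\lambda^{(n^2-2)(n+1)/16+\varepsilon}$ for $\SL_n(\Z)$. Theorem \ref{thm:A} gives the exponent $(n^3+5n-6)/24$, which is smaller for $n\geq3$. As in \cite{BT,BHM}, we combine a local bound with decay in the cusp. The large values on compact sets found in \cite{RS,BM} come from distinguished forms, which is a different mechanism.

The operator with cuspidal image that we use is due to Lindenstrauss and Venkatesh \cite{LV}, who state their results for split adjoint groups; see also \cite{FL}. On the modular surface they showed that it is non-zero by applying it to Fourier modes high in the cusp. Theorem \ref{thm:C} turns that idea into a uniformly bounded right inverse for one Fourier coefficient, on any isotropic group. Existence of cusp forms with non-zero Fourier coefficients was studied by means of Poincar\'e series in \cite{MM}.

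\subsection{Structure of the paper}

In \S\ref{sec:prel} we set up notation, state two lemmas from reduction theory and recall the spherical transform. In \S\ref{sec:upper} we bound and count the cusp forms in a spectral window. In \S\ref{sec:lower} we prove Theorem \ref{thm:C} and deduce Theorems \ref{thm:A} and \ref{thm:B}. Examples are worked out in \S\ref{sec:ex}. The lemmas from reduction theory are proved in Appendix \ref{app}.

\section{Preliminaries on cusps and spherical transforms}\label{sec:prel}

\subsection{Roots and horospherical coordinates}

Let $\mathbf A$ be the maximal $\Q$-split torus whose centralizer is $\bM$. Let $\Phi^+$ be the set of its roots in $\fu$, with multiplicities $n_\beta$, and let $\Pi$ be the set of simple roots. Let $\eta$ be the element of $\operatorname{Lie}\mathbf A$ with $\alpha(\eta)=1$ for all $\alpha\in\Pi$. Then $\fg_i$ is the $i$-eigenspace of $\operatorname{ad}\eta$, and $a_T=\exp((\log T)\eta)$ is central in $M=\bM(\R)$.

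\begin{lemma}\label{lem:faith}
The Lie algebra $\fu$ is generated by $\fg_1$, and $\bM(\Q)$ acts faithfully on $\fg_{-1}$.
\end{lemma}

\begin{proof}
For a compatible ordering, each absolute simple root restricts to $0$ or to an element of $\Pi$. It therefore takes the value $0$ or $1$ on $\eta$, which gives the first claim. Suppose that $m\in\bM(\Q)$ is trivial on $\fg_{-1}$. By duality it is trivial on $\fg_1$, hence on the subalgebra generated by all $\fg_i$ with $i\neq0$. This subalgebra is a non-zero ideal, so it equals $\fg$. Since $\bG$ is adjoint, $m=1$.
\end{proof}

We choose $K$, with Cartan involution $\theta$ and decomposition $\fg\otimes\R=\mathfrak k\oplus\fp$, so that $\fp$ contains the Lie algebra of $\mathbf A(\R)$. We extend the latter to a maximal abelian subspace $\fa\subset\fp$, and order the roots of $\fa$ compatibly with $\bP$. The Killing form identifies $\fa$ with $\fa^*$.

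Put $X_M=Mo$. The map $(u,y)\mapsto uy$ is a diffeomorphism $U\times X_M\to X$, so $\dim X_M=d-N$. In these coordinates the invariant measure is $\delta(y)^{-1}du\,dy$, where $\delta$ is the modulus character of $\bP$. Since $\delta(a_T)=T^{\kappa+N}$, we have
\begin{equation}\label{=vol}
\vol(\Gamma_U\backslash X_T)\asymp T^{-\kappa-N}.
\end{equation}
A smooth function $b$ on $X_M$ supported in $\Omega o$ defines $w_b\in\cW_T(f)$ by $w_b(ua_Ty)=\psi_f(u)b(y)$. Equivalently,
\begin{equation}\label{=wb}
w_b(a_Tuy)=\psi_{Tf}(u)\,b(y).
\end{equation}

The group $\Gamma$ preserves a lattice in $\fg$. Let $K_\fin=\prod_pK_p$ be the stabilizer in $\bG(\A_\fin)$ of the completion of this lattice. Then $\Gamma$ has finite index in $\Gamma'=\bG(\Q)\cap K_\fin$.

\subsection{Reduction theory}

A Siegel set has the form $\mathfrak S=\omega A_tK$. Here $\omega\subset\bP(\R)$ is compact, $t>0$, and $A_t$ consists of the $a\in\mathbf A(\R)^0$ with $\alpha(a)\geq t$ for all $\alpha\in\Pi$. We use two facts from \cite[\S\S13, 15]{Bor}. For a suitable $\mathfrak S$, finitely many translates $c\mathfrak S$ with $c\in\bG(\Q)$ cover $\Gamma\backslash G$. For any two Siegel sets, only finitely many $\gamma\in\Gamma$ satisfy $\gamma\mathfrak S\cap\mathfrak S'\neq\emptyset$.

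The next two lemmas are of a standard kind, and are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:high}
For every compact $C\subset\bG(\A)$ there is a finite set $E\subset\bM(\Q)$ with the following property. If $T$ is large, $\gamma\in\bG(\Q)$, and $\gamma\bU(\A)a_TC$ meets $\bU(\A)a_TC$, then $\gamma\in\bU(\Q)E$.
\end{lemma}

With $C=\Omega K\times K_\fin$, this shows that
\begin{equation}\label{=fibres}
\text{the fibres of }\ \Gamma_U\backslash X_T\to Y\ \text{ have $O(1)$ elements.}
\end{equation}

\begin{lemma}\label{lem:short}
Fix a Siegel set $\omega A_tK$. For $a\in A_t$, $x\in U\omega a\,o$ and $R\geq1$ we have
\[
\#\{\gamma\in\Gamma:\dist(x,\gamma x)\leq2/R\}\ll n_R(a):=\prod_{\beta\in\Phi^+}\bigl(1+\beta(a)/R\bigr)^{n_\beta}.
\]
\end{lemma}

\subsection{Spherical transforms}\label{sec:sph}

Let $H:X\to\fa$ be the Iwasawa projection and $\rho_\infty$ the half-sum of the positive roots of $\fa$, with multiplicities. A compactly supported $K$-invariant distribution $k$ on $X$ defines an invariant convolution operator. We write $\hat k(\nu)$ for its eigenvalue on $e^{(\rho_\infty+\nu)(H(x))}$, where $\nu\in\fa^*_\C$. The possible disconnectedness of $G$ is harmless, because $G=Z_K(\fa)G^0$. We need the following facts, see \cite[Chapters II and IV]{Hel} and \cite{EHO}.

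\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The transforms of smooth $k$ supported in the ball of radius $\varepsilon$ are the Laplace transforms of the $W$-invariant smooth functions on $\fa$ supported in the ball of radius $\varepsilon$. The Plancherel density at $i\xi\in i\fa^*$ is $O((1+|\xi|)^{d-r})$.
\item\label{S2} The map $k\mapsto\hat k$ is an algebra isomorphism from the compactly supported $K$-invariant distributions onto the Laplace transforms of the compactly supported $W$-invariant distributions on $\fa$. The same holds for the standard Levi subgroups of $G$.
\item\label{S3} Invariant differential operators correspond to $W$-invariant polynomials. The principal symbol of the operator attached to a homogeneous polynomial is the $K$-invariant extension of that polynomial to $\fp$.
\item\label{S4} The parameters $\nu$ of spherical unitary representations have bounded real part.
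\end{enumerate}

Let $\nu_j\in\fa^*_\C/W$ be the parameter of $\phi_j$. By \ref{S4}, $\lambda_j=|\Im\nu_j|^2+O(1)$.

Let $\mathcal E$ be the algebra of $W$-invariant finite sums $\sum_Hc_He^{\nu(H)}$ with $H\in\fa$. By \ref{S2} its elements are convolution operators with compactly supported kernels. By \ref{S4} and the spectral theorem, they are bounded on the $K$-fixed vectors of any unitary representation of $G$.

Fix a maximal $\Q$-torus $\mathbf T$ of $\bM$. Choose a large prime $p$ that splits completely in its splitting field. Then $K_p$ is hyperspecial and $\mathbf T$ extends to a split maximal torus over $\Z_p$. Let $W_p$ be the Weyl group of $\mathbf T$, and let $\mathbf T\bU_0\subset\bP$ be a Borel subgroup over $\Q_p$, with modulus character $\delta_0$. Note that $\bU\subset\bU_0$.

For $\mu\in X_*(\mathbf T)$ let $\epsilon_\mu$ be $\delta_0(\mu(p))^{1/2}$ times the characteristic function of $\bU_0(\Q_p)\mu(p)K_p$. The Satake transform
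\begin{equation}\label{=Sat}
B\longmapsto\sum_\mu\Bigl(\int_{\bG(\Q_p)}B(g)\,\epsilon_\mu(g)\,dg\Bigr)e^\mu
\end{equation}
identifies the spherical Hecke algebra $\mathcal H_p$ with $\C[X_*(\mathbf T)]^{W_p}$, and likewise for Levi subgroups \cite[\S4]{Car}. We let $B\in\mathcal H_p$ act by $BF(x)=\int B(g)F(xg)\,dg$.

\section{Bounding cusp forms in spectral windows}\label{sec:upper}

In this section $\mu\in\fa^*$ and $R$ satisfy $|\mu|\leq T$ and $\log T\leq R\leq T$. We let $J(\mu,R)$ be the set of $j$ such that $|\Im\nu_j-\mu|\leq R$ for some representative of $\nu_j$.

\subsection{A pointwise bound}

Fix a Siegel set $\omega A_tK$, and put $y(a)=\max_{\alpha\in\Pi}\alpha(a)$.

\begin{prop}\label{prop:upper}
For every $l\geq0$, every $a\in A_t$ and every $g\in\omega aK$ we have
\[
\sum_{j\in J(\mu,R)}|\phi_j(g)|^2\ll_l T^{d-r}R^r\,n_R(a)\,\bigl(1+y(a)/T\bigr)^{-l}.
\]
\end{prop}

\begin{proof}
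We may assume that $l$ is an integer. It suffices to bound $|F(g)|^2$ by the right-hand side for $F=\sum_{j\in J(\mu,R)}c_j\phi_j$ with $\sum|c_j|^2=1$.

We first bound the derivatives of $F$. Let $h$ be the Fourier transform of a smooth function supported in the unit ball of $\fa$, chosen so that $h\geq0$ on $\fa^*$ and $h\geq1$ on the unit ball of $\fa^*$. By \ref{S1} there is a smooth $k$, supported in the ball of radius $1/R$, with
\[
\hat k(\nu)=\sum_{s\in W}h\bigl((-is\nu-\mu)/R\bigr).
\]
By \ref{S4} we have $\Re\hat k(\nu_j)\geq1-O(1/R)\geq1/2$ for $j\in J(\mu,R)$.

Let $D$ be a fixed element of degree at most $2l$ in the enveloping algebra, acting by right differentiation. Differentiating the identity $\hat k(\nu_j)\phi_j(g')=\int_X\phi_j(x)k(g'^{-1}x)\,dx$ gives
\[
\hat k(\nu_j)\,D\phi_j(g')=\int_Y\phi_j(x)\sum_{\gamma\in\Gamma}k_D(g'^{-1}\gamma x)\,dx.
\]
Here $k_D$ is obtained from $k$ by a fixed differential operator of order at most $2l$. The elliptic estimate on the unit ball and the Plancherel formula give
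\[
\|k_D\|_2^2\ll\|(1+\Delta)^lk\|_2^2\ll T^{4l+d-r}R^r,
\]
where $\Delta$ is the non-negative Laplacian. If $g'\in U\omega aK$, then by Lemma \ref{lem:short} the sum over $\gamma$ has $O(n_R(a))$ non-zero terms for each $x$. The inequalities of Bessel and Cauchy--Schwarz now yield
\begin{equation}\label{=deriv}
|DF(g')|^2\ll T^{4l+d-r}R^r\,n_R(a)\qquad(g'\in U\omega aK).
\end{equation}

Next we use cuspidality, by the classical argument for rapid decay, cf.\ \cite[I.2.10]{MW}. Choose $\alpha\in\Pi$ with $\alpha(a)=y(a)$. Let $V$ be the group of real points of the unipotent radical of the maximal parabolic subgroup attached to $\alpha$, and let $(Z_i)$ be a basis of its Lie algebra. The function $F_g(v)=F(vg)$ has mean zero on the compact connected manifold $(\Gamma\cap V)\backslash V$. So do all its derivatives along the $Z_i$. A function of mean zero on this manifold is bounded by a constant times the supremum of its first derivatives. Iterating, we get
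\[
|F(g)|\ll_l\max_{i_1,\dots,i_{2l}}\|Z_{i_1}\cdots Z_{i_{2l}}F_g\|_\infty .
\]
Differentiating $F_g$ along $Z_i$ amounts to differentiating $F$ along $\Ad(g^{-1})Z_i$. This vector has norm $O(1/y(a))$, since $\beta(a)\gg\alpha(a)$ for every root $\beta$ in $V$. By \eqref{=deriv},
\[
|F(g)|^2\ll_l(T/y(a))^{4l}\,T^{d-r}R^r\,n_R(a).
\]
We use this when $y(a)\geq T$, and the case $l=0$ of \eqref{=deriv} otherwise.
\end{proof}

\subsection{The supremum and the number of forms}

Proposition \ref{prop:upper} applies equally to $c^{-1}\Gamma c$ for $c\in\bG(\Q)$. In the next two proofs we may therefore work on a single Siegel set.

\begin{cor}\label{cor:sup}
We have $\sup_Ye_T\ll T^{d+\kappa}$.
\end{cor}

\begin{proof}
If $\beta$ has height $i$, then $\beta(a)\leq y(a)^i$, and so
\[
1+\beta(a)/T\leq T^{i-1}(1+y(a)/T)^i.
\]
Hence $n_T(a)\leq T^\kappa(1+y(a)/T)^{\kappa+N}$. Proposition \ref{prop:upper} with $l=\kappa+N$ gives $\sum_{j\in J(0,T)}|\phi_j|^2\ll T^{d+\kappa}$. Finally, $\lambda_j\leq T^2$ implies $j\in J(0,2T)$.
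\end{proof}

\begin{cor}\label{cor:count}
We have $\#J(\mu,R)\ll T^{d-r}R^r$. In particular, the number of $j$ with $\lambda_j\leq T^2$ is $O(T^d)$.
\end{cor}

\begin{proof}
Integrate Proposition \ref{prop:upper}, with $l=\#\Pi$, over the Siegel set. On $A_t$ we have
\[
n_R(a)\,\delta(a)^{-1}=\prod_{\beta\in\Phi^+}\bigl(\beta(a)^{-1}+R^{-1}\bigr)^{n_\beta}\ll\prod_{\alpha\in\Pi}\bigl(\alpha(a)^{-1}+R^{-1}\bigr).
\]
Each simple root thus contributes a factor
\[
\int_t^\infty\bigl(y^{-1}+R^{-1}\bigr)(1+y/T)^{-1}\,\frac{dy}y\ll1+\frac{\log T}R\ll1.\qedhere
\]
\end{proof}

\section{Prescribing a Fourier coefficient}\label{sec:lower}

\subsection{An operator with cuspidal image}

Put $\mathbf Y=\bG(\Q)\backslash\bG(\A)/KK_\fin$. One of its connected components is $\Gamma'\backslash X$. The commutative algebra $\mathcal E\otimes\mathcal H_p$ acts on $C_c^\infty(\mathbf Y)$ by $L^2$-bounded operators. Using \eqref{=Sat}, we write its elements as sums $\sum_\mu c_\mu e^\mu$ with $c_\mu\in\mathcal E$.

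We construct the operator of \cite{LV} as a product of resultants. In this form the construction applies to non-split groups, and one coefficient is visibly invertible.

\begin{prop}\label{prop:aleph}
There are $\aleph\in\mathcal E\otimes\mathcal H_p$ and $\Lambda\in X_*(\mathbf T)$ such that
\begin{enumerate}
\item\label{it:cusp} $\aleph F$ is cuspidal for every $F\in C_c^\infty(\mathbf Y)$;
\item\label{it:monic} the coefficient of $e^\Lambda$ in $\aleph$ is $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbf Q=\mathbf L\mathbf V$ be a standard maximal proper parabolic $\Q$-subgroup, with modulus character $\delta_{\mathbf Q}$. Let $\mathcal V$ be the space of smooth functions on
\[
\mathbf V(\A)\mathbf L(\Q)\backslash\bG(\A)/KK_\fin .
\]
Choose a non-zero cocharacter $\varpi$ of $\mathbf A$ that is central in $\mathbf L$. Write $z=\varpi(p)\in\mathbf A(\Q)$ as $z_\infty z_pz'$, where $z'$ is its component at the finite places other than $p$.

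The set $\mathbf Q(\A_\fin)\backslash\bG(\A_\fin)/K_\fin$ is finite, say with representatives $g_i$. The element $z'$ lies in a compact group, so some power of it lies in the open subgroup $\bigcap_ig_iK_\fin g_i^{-1}$. After replacing $\varpi$ by a multiple we may assume that $z'$ itself does. As $z'$ is central in $\mathbf L(\A)$, left translation by $z'$ is then trivial on $\mathcal V$. Left translation by $z\in\mathbf L(\Q)$ is trivial too.

For $v\in\{\infty,p\}$ define an operator on $\mathcal V$ by
\[
S_vF(g)=\delta_{\mathbf Q}(z_v)^{-1/2}F(z_vg).
\]
These operators commute with $\mathcal E\otimes\mathcal H_p$. By the previous paragraph and the product formula,
\begin{equation}\label{=SS}
S_\infty S_p=1.
\end{equation}

Consider the monic polynomials
\[
R_p(x)=\prod_{\mu\in W_p\varpi}(x-e^\mu)\in\mathcal H_p[x],\qquad
R_\infty(x)=\prod_{H\in W\varpi}\bigl(x-p^{-\nu(H)}\bigr)\in\mathcal E[x].
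\]
We claim that $R_p(S_p)=0$ and $R_\infty(S_\infty^{-1})=0$ on $\mathcal V$. This is a local statement about functions $F$ on $\mathbf V(\Q_v)\backslash\bG(\Q_v)/K_v$, where $K_\infty=K$. By the Iwasawa decomposition, $F$ is determined by the restriction of $\delta_{\mathbf Q}^{-1/2}F$ to $\mathbf L(\Q_v)$. On this restriction, a spherical kernel acts through its constant term along $\mathbf Q$, which has the same spherical transform. The operator $S_v$ acts as translation by the central element $z_v$. Its transform is $e^\varpi$ for $v=p$, and $p^{\nu(\varpi)}$ for $v=\infty$. Thus $R_p(S_p)$ and $R_\infty(S_\infty^{-1})$ act as convolutions on $\mathbf L(\Q_v)$ whose transforms vanish. The claim follows from the injectivity of the transforms on $\mathbf L$.

By \eqref{=SS}, both polynomials vanish at $x=S_p$. Their resultant
\[
\aleph_{\mathbf Q}=\prod_{\mu\in W_p\varpi}\ \prod_{H\in W\varpi}\bigl(e^\mu-p^{-\nu(H)}\bigr)\in\mathcal E\otimes\mathcal H_p
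\]
lies in the ideal that they generate in $(\mathcal E\otimes\mathcal H_p)[x]$. It therefore annihilates $\mathcal V$. Put $\aleph=\prod_{\mathbf Q}\aleph_{\mathbf Q}$. Constant terms commute with right convolution, so \ref{it:cusp} holds.

For \ref{it:monic}, choose a linear form $\xi$ on $X_*(\mathbf T)\otimes\R$ that is non-zero on every $\mu$ occurring in these products. When $\aleph$ is multiplied out, exactly one term has an exponent with maximal value of $\xi$. It takes $e^\mu$ from the factors with $\xi(\mu)>0$, and $-p^{-\nu(H)}$ from the others. Since $W$ fixes no non-zero vector of $\fa$, we have $\sum_{H\in W\varpi}H=0$. The coefficient of this term is therefore $\pm1$. We let $\Lambda$ be its exponent, and change the sign of $\aleph$ if necessary.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}\label{sec:PfC}

When $\bG$ is not quasi-split, the stabilizer in $\bM(\Q)$ of a non-degenerate character can be infinite. We deal with this by fixing all supports first and choosing the character last.

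\begin{proof}[Proof of Theorem \ref{thm:C}]
A cuspidal function for $\Gamma'$ is also cuspidal for $\Gamma$, so we may assume $\Gamma=\Gamma'$. Write $\aleph=\sum_iA_i\otimes B_i$ with $A_i\in\mathcal E$ and $B_i\in\mathcal H_p$. By \eqref{=Sat} and Proposition \ref{prop:aleph}\ref{it:monic},
\begin{equation}\label{=one}
\sum_i\Bigl(\int B_i(g)\,\epsilon_\Lambda(g)\,dg\Bigr)A_i=1.
\end{equation}

Let $C_\infty\subset G$ be a compact bi-$K$-invariant set whose interior contains $K$ and the supports of the $A_i$. Let $C_p$ be the union of $K_p$ and the supports of the $B_i$. Put
\[
C_\fin=C_pK_\fin,\qquad C=\Omega C_\infty\times C_\fin,
\]
and let $E\subset\bM(\Q)$ be the finite set given by Lemma \ref{lem:high}.

We now choose $f\in\fg_{-1}$ in the given Zariski open set so that
\begin{enumerate}[label=(\alph*)]
\item\label{it:a} the adelic character $\psi_f$ is trivial on $\bU(\A_\fin)\cap C_\fin C_\fin^{-1}$;
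\item\label{it:b} $\Ad(m^{-1})f\neq f$ for all $m\in E\setminus\{1\}$.
\end{enumerate}
Here $\psi_f$ is extended to $\bU(\Q)\backslash\bU(\A)$ using the character of $\A/\Q$ that equals $e^{2\pi ix}$ on $\R$. The set in \ref{it:a} is compact, so \ref{it:a} holds for all $f$ in some lattice, and a lattice is Zariski dense. By Lemma \ref{lem:faith}, condition \ref{it:b} removes only finitely many proper subspaces. Thus $f$ exists. By \ref{it:a}, $\psi_f$ is trivial on $\bU(\A_\fin)\cap K_\fin$, so its real component is trivial on $\Gamma_U$.

Define a function on $\bG(\A_\fin)/K_\fin$ by
\[
w_\fin(uc)=\psi_f(u)\,\epsilon_\Lambda(c_p)\qquad(u\in\bU(\A_\fin),\ c\in C_\fin),
\]
and by zero outside $\bU(\A_\fin)C_\fin$. It is well defined by \ref{it:a} and the left $\bU(\Q_p)$-invariance of $\epsilon_\Lambda$. Given $w\in\cW_T(f)$, put
\[
\mathbf w=w\otimes w_\fin,\qquad
\mathbf p(g)=\sum_{\gamma\in\bU(\Q)\backslash\bG(\Q)}\mathbf w(\gamma g),\qquad
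\mathbf F=\aleph\,\mathbf p.
\]
Then $\mathbf p$ and $\mathbf F$ lie in $C_c^\infty(\mathbf Y)$, and $\mathbf F$ is cuspidal. A superscript $f$ will also denote the $\psi_f$-coefficient along $\bU(\Q)\backslash\bU(\A)$.

The function $\mathbf w$ is supported in $\bU(\A)a_TC$. For $g$ in this set, Lemma \ref{lem:high} gives $\mathbf p(g)=\sum_{m\in E}\mathbf w(mg)$. The term indexed by $m$ transforms under $\bU(\A)$ by the character attached to $\Ad(m^{-1})f$. Hence \ref{it:b} implies
\begin{equation}\label{=pf}
\mathbf p^f=\mathbf w\quad\text{on }\bU(\A)a_TC.
\end{equation}
Unfolding one factor in $\|\mathbf p\|_2^2$ and using \eqref{=pf}, we get $\|\mathbf p\|_2\asymp\|w\|_2$. Since $\aleph$ is bounded, $\|\mathbf F\|_2\ll\|w\|_2$.

Let $g\in Ua_T\Omega$. We have $\mathbf F^f(g)=(\aleph\,\mathbf p^f)(g)$, which depends only on the restriction of $\mathbf p^f$ to $gC_\infty\times C_\fin$. That set lies in $\bU(\A)a_TC$. By \eqref{=pf} and \eqref{=one},
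\[
\mathbf F^f(g)=\sum_i(A_iw)(g)\,(B_iw_\fin)(1)=\sum_i\Bigl(\int B_i\,\epsilon_\Lambda\Bigr)(A_iw)(g)=w(g).
\]
Let $F$ be the restriction of $\mathbf F$ to $Y$. By strong approximation for unipotent groups, the constant terms and the Fourier coefficient of $F$ are restrictions of those of $\mathbf F$. So $F$ has the required properties.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:A} and Theorem \ref{thm:B}\ref{it:B1}}\label{sec:PfA}

Fix $f$ as in Theorem \ref{thm:C}. For $w\in\cW_T(f)$ put
\[
P_w(x)=\sum_{\gamma\in\Gamma_U\backslash\Gamma}w(\gamma x),\qquad
c_j(w)=\langle P_w,\phi_j\rangle=\int_{\Gamma_U\backslash X_T}w\,\overline{\phi_j}.
\]

\begin{prop}\label{prop:frame}
There is a constant $c>0$ with the following property. Let $w\in\cW_T(f)$. Let $D_1,\dots,D_k$, with $k\leq r$, be invariant differential operators such that $\|(D_i-z_i)w\|_2\leq t_i\|w\|_2$ for some $z_i\in\C$ and $t_i>0$. Let $J$ be the set of $j$ with $|\hat D_i(\nu_j)-z_i|\leq ct_i$ for all $i$. Then
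\[
\sum_{j\in J}|c_j(w)|^2\gg\|w\|_2^2 .
\]
\end{prop}

\begin{proof}
Let $F$ be given by Theorem \ref{thm:C}. Unfolding gives $\langle F,P_w\rangle=\|w\|_2^2$. Since $F$ is cuspidal,
\[
\sum_j|c_j(w)|^2\geq\|w\|_2^4/\|F\|_2^2\gg\|w\|_2^2 .
\]
On the other hand, $w_i=(D_i-z_i)w$ lies in $\cW_T(f)$ and $c_j(w_i)=(\hat D_i(\nu_j)-z_i)\,c_j(w)$. By Bessel's inequality and \eqref{=fibres},
\[
\sum_j|\hat D_i(\nu_j)-z_i|^2|c_j(w)|^2\leq\|P_{w_i}\|_2^2\ll t_i^2\|w\|_2^2.
\]
Hence the indices outside $J$ contribute $O(c^{-2}\|w\|_2^2)$ to $\sum_j|c_j(w)|^2$. It remains to take $c$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and Theorem \ref{thm:B}\ref{it:B1}]
The upper bound in Theorem \ref{thm:A} is Corollary \ref{cor:sup}.

In a coordinate chart inside $\Omega o\subset X_M$, take $\gg T^{d-N}$ translates $b$ of a fixed bump function scaled by $1/T$, with disjoint supports. By \eqref{=wb} and the invariance of $\Delta$,
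\[
|\Delta w_b(a_Ty)|\ll T^2|b(y)|+T|\nabla b(y)|+|\nabla^2b(y)|.
\]
As $|\Delta w_b|$ is left $U$-invariant, this gives $\|\Delta w_b\|_2\ll T^2\|w_b\|_2$. Proposition \ref{prop:frame} provides a constant $c_0$ such that
\[
\sum_{\lambda_j\leq(c_0T)^2}|c_j(w_b)|^2/\|w_b\|_2^2\gg1 .
\]
The functions $w_b$ are orthogonal in $L^2(\Gamma_U\backslash X_T)$. Summing over $b$ and applying Bessel's inequality to each $\phi_j$ in this space, we obtain
\begin{equation}\label{=mass}
\int_{\Gamma_U\backslash X_T}e_{c_0T}(x)\,dx\gg T^{d-N}.
\end{equation}
By \eqref{=vol} it follows that $\sup_Ye_{c_0T}\gg T^{d+\kappa}$.

By \eqref{=mass} and Corollary \ref{cor:count}, some $j$ with $\lambda_j\leq(c_0T)^2$ satisfies $\int_{\Gamma_U\backslash X_T}|\phi_j|^2\gg T^{-N}$. H\"older's inequality, together with \eqref{=vol} and \eqref{=fibres}, gives
\[
T^{-N/2}\ll\|\phi_j\|_q\,T^{-(\kappa+N)(1/2-1/q)}.
\]
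Replacing $T$ by $T/c_0$ completes both proofs.
\end{proof}

\subsection{Turning points}\label{sec:turn}

In this subsection $\bP$ remains minimal over $\R$. Then $d=N+r$, and the group $U\exp\fa$ acts simply transitively on $X$. We will gain a power of $T$ by using a bump function with little oscillation in the directions of $\fa$. A symmetry makes it an unusually good approximate eigenfunction of the operators of even degree.

\begin{lemma}\label{lem:reg}
The elements $f\in\fg_{-1}\otimes\R$ for which $f-\theta f$ is regular in $\fp$ form a non-empty Zariski open set.
\end{lemma}

\begin{proof}
Openness is clear. By our hypothesis, every simple root $\alpha$ of $\fa$ satisfies $\alpha(\eta)=1$. So $\eta$ is regular, and $2\eta=\sum_\alpha c_\alpha\alpha^\vee$ with all $c_\alpha>0$. Choose $f_\alpha$ in the root space of $-\alpha$ with $[-\theta f_\alpha,f_\alpha]=c_\alpha\alpha^\vee$, and put $f=\sum_\alpha f_\alpha$. A difference of two distinct simple roots is not a root, so $(-\theta f,2\eta,f)$ is an $\mathfrak{sl}_2$-triple. Hence $f-\theta f$ is $K$-conjugate to $2\eta$.
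\end{proof}

Apply Theorem \ref{thm:C} to this open set. For the resulting $f$, put $v=2\pi(f-\theta f)$, and let $\mu_0\in\fa^*$ be a regular element that is $K$-conjugate to $v$. Let $\tau_1,\dots,\tau_r$ be real homogeneous basic invariants of $W$, of degrees $d_i$. We use the same letters for their extensions to $\fp$, and let $D_i$ be the operator with $\hat D_i=\tau_i$. Put $\varepsilon_i=2/3$ if $d_i$ is even, and $\varepsilon_i=1/3$ if $d_i$ is odd.

Fix a non-zero $b_0\in C_c^\infty(\fa)$, and let $w=w_b$ with $b(\exp(H)o)=b_0(T^{2/3}H)$. Then
\begin{equation}\label{=norms}
\|w\|_1\asymp\|w\|_2^2\asymp T^{-\kappa-N-2r/3}.
\end{equation}

\begin{lemma}\label{lem:quasi}
For each $k$ we have $\|(D_k-\tau_k(iT\mu_0))w\|_2\ll T^{d_k-\varepsilon_k}\|w\|_2$.
\end{lemma}

\begin{proof}
Regard $D_k$ as a left-invariant operator on $U\exp\fa$. In bases $(Z_s)$ of $\fu$ and $(H_s)$ of $\fa$, the Poincar\'e--Birkhoff--Witt theorem gives
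\[
D_k=\sum_{|I|+|L|\leq d_k}c_{I,L}\,Z^IH^L.
\]
Put $x_s(H)=2\pi\langle f,\Ad(\exp H)Z_s\rangle$. For $\xi\in\fa$, pairing with $v+\xi\in\fp$ sends $Z_s$ to $x_s(0)$ and $H_s$ to $\xi_s=\langle\xi,H_s\rangle$. So \ref{S3} gives
\begin{equation}\label{=symbol}
\sum_{|I|+|L|=d_k}c_{I,L}\,x(0)^I\xi^L=\tau_k(v+\xi).
\end{equation}

By \eqref{=wb}, the left translate of $w$ by $a_T$ is the function $u\exp H\mapsto\psi_{Tf}(u)\,b_0(T^{2/3}H)$. The monomial $Z^IH^L$ sends it to
\[
(iT)^{|I|}\,T^{2|L|/3}\,x(H)^I\,\psi_{Tf}(u)\,(\partial^Lb_0)(T^{2/3}H).
\]
On the support we have $x(H)=x(0)+O(T^{-2/3})$. The terms with $|I|+|L|<d_k$ or $|L|\geq2$ are $O(T^{d_k-2/3})$. In the remaining terms we may replace $x(H)$ by $x(0)$, with the same error.

By \eqref{=symbol}, the remaining terms with $L=0$ then multiply the function by $(iT)^{d_k}\tau_k(v)=\tau_k(iT\mu_0)$. Those with $|L|=1$ are $O(T^{d_k-1/3})$, which proves the lemma for odd $d_k$. Their coefficients are the first derivatives of $\xi\mapsto\tau_k(v+\xi)$ at $0$. It remains to show that these vanish for even $d_k$.

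The automorphism that acts on each $\fg_s$ by $(-1)^s$ commutes with $\theta$ and fixes $\fa$ pointwise. It therefore preserves $\tau_k$. It also sends $v$ to $-v$. Hence
\[
\tau_k(v+\xi)=\tau_k(-v+\xi)=(-1)^{d_k}\tau_k(v-\xi).
\]
For even $d_k$ this is an even function of $\xi$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}\ref{it:B2}]
By Lemma \ref{lem:quasi} and Proposition \ref{prop:frame}, we have $\sum_{j\in J}|c_j(w)|^2\gg\|w\|_2^2$, where each $j\in J$ satisfies
\begin{equation}\label{=box}
\bigl|\tau_k\bigl(\nu_j/(iT)\bigr)-\tau_k(\mu_0)\bigr|\ll T^{-\varepsilon_k}\qquad(1\leq k\leq r).
\end{equation}
The map $\tau=(\tau_1,\dots,\tau_r)$ is proper on $\fa^*_\C$, and its fibres are the $W$-orbits. So $\lambda_j\ll T^2$, and we can choose the representatives $\nu_j$ so that $\nu_j/(iT)$ is close to $\mu_0$. By \ref{S4}, the bounds \eqref{=box} also hold with $\nu_j/(iT)$ replaced by $\Im\nu_j/T$.

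Since $\mu_0$ is regular, $\tau$ is a diffeomorphism near $\mu_0$. The real box \eqref{=box} has $r_+$ sides of order $T^{-2/3}$ and $r-r_+$ sides of order $T^{-1/3}$. Thus the points $\Im\nu_j$, $j\in J$, are covered by $O(T^{(r-r_+)/3})$ balls of radius $T^{1/3}$. Corollary \ref{cor:count}, with $T$ replaced by a constant multiple, gives
\[
\#J\ll T^{(r-r_+)/3}\cdot T^{N+r/3}=T^{N+2r/3-r_+/3}.
\]
We have $|c_j(w)|\leq\|\phi_j\|_\infty\|w\|_1$. By \eqref{=norms}, some $j\in J$ therefore satisfies
\[
\|\phi_j\|_\infty^2\gg\frac{\|w\|_2^2}{\|w\|_1^2\,\#J}\gg T^{\kappa+r_+/3}.
\]
Rescaling $T$ by a constant finishes the proof.
\end{proof}

\section{Applications and examples}\label{sec:ex}

Each $\phi_j$ is bounded. So whenever an exponent in Theorem \ref{thm:B} is positive, the theorem produces infinitely many distinct forms, and $T$ may be replaced by $\lambda_j^{1/2}$ in the bound. In this section lattices in non-adjoint groups are replaced by their images in the adjoint group.

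\subsection{Split groups}

Let $\bG$ be split over $\Q$, with exponents $m_1,\dots,m_r$. The number of positive roots of height $i$ is the number of exponents that are at least $i$. Hence
\begin{equation}\label{=split}
\kappa=\sum_k\binom{m_k}2,\qquad N=\sum_km_k,\qquad d=N+r,
\end{equation}
and $r_+$ is the number of odd exponents.

\begin{cor}\label{cor:split}
Let $\bG$ be split and simple over $\Q$, and let $\Gamma$ be any arithmetic subgroup. Then \eqref{=Sar} fails globally for cusp forms on $Y$ unless the type is $A_1$, $A_2$, $A_3$ or $B_2$. If the type is also different from $A_4$, then \eqref{=Hor} fails globally.
\end{cor}

\begin{proof}
By Theorem \ref{thm:B}, the bound \eqref{=Hor} fails when $\kappa\geq d$. Formula \eqref{=split} gives the following values of $(\kappa,d)$:
\begin{align*}
A_{n-1}&:\ \Bigl(\tbinom n3,\ \tfrac12n(n+1)-1\Bigr),\\
B_n,\ C_n&:\ \Bigl(\tfrac16n(n-1)(4n+1),\ n(n+1)\Bigr),\\
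D_n&:\ \Bigl(\tfrac23n(n-1)(n-2),\ n^2\Bigr).
\end{align*}
Here $\kappa\geq d$ for $n\geq6$, $n\geq3$ and $n\geq4$ respectively. For $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ the values are $(10,8)$, $(86,28)$, $(120,42)$, $(336,70)$, $(1120,128)$.

In type $A_4$, Theorem \ref{thm:B}\ref{it:B2} gives the exponent $8/3$, while the exponent in \eqref{=Sar} is $5/2$.
\end{proof}

The corollary makes no claim about the excluded types. For $\Sp_4(\Z)$ our lower bound is $\lambda^{11/12}$, just below the bound $\lambda$ in \eqref{=Sar}.

\subsection{Groups that are not split}

In the following examples the rational and real ranks agree, so Theorem \ref{thm:B}\ref{it:B2} applies.

Consider the quadratic form $x_1^2+\dots+x_n^2-y_1^2-y_2^2-y_3^2$ with $n\geq4$. The relative root system is $B_3$, and the short roots have multiplicity $n-3$ and heights $1,2,3$. Thus $\kappa=13+3(n-4)=3n+1$, while $d=3n$ and $r_+=3$. We obtain cusp forms with $\|\phi\|_\infty\gg\lambda^{(3n+2)/4}$, and \eqref{=Hor} fails globally for all these $n$.

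Next take a form of $E_{7(-25)}$ of rational rank three, so that $X$ is the exceptional tube domain. The relative root system is $C_3$. The long roots have multiplicity $1$ and heights $1,3,5$. The short roots have multiplicity $8$ and heights $1,1,2,2,3,4$. Thus $\kappa=62$, $d=54$ and $r_+=3$, which gives the exponent $63/4$.

In real rank one, $\kappa$ equals $0$, $1$, $3$ or $7$ for real, complex, quaternionic or octonionic hyperbolic space of dimension at least two over the respective algebra. Every non-compact arithmetic quotient thus carries cusp forms with sup norm $\gg\lambda^{1/12}$, $\lambda^{1/3}$, $\lambda^{5/6}$ or $\lambda^{11/6}$ respectively.

\subsection{Sobolev embeddings and moments}

Let $H^s_{\rm cusp}$ be the space of functions $\sum_jc_j\phi_j$ for which $\sum_j(1+\lambda_j)^s|c_j|^2$ is finite.

\begin{cor}\label{cor:Sob}\hfill
\begin{enumerate}
\item The space $H^s_{\rm cusp}$ embeds continuously in $L^\infty(Y)$ if $s>(d+\kappa)/2$, and does not if $0\leq s<(d+\kappa)/2$.
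\item If $\kappa>0$ and $q>2+2N/\kappa$, then $\|\phi_j\|_q$ grows at least like a power of $\lambda_j$ along a subsequence.
\end{enumerate}
\end{cor}

\begin{proof}
The square of the norm of the embedding is $\sup_x\sum_j(1+\lambda_j)^{-s}|\phi_j(x)|^2$. For $s>(d+\kappa)/2$ it is finite, by Theorem \ref{thm:A} and a dyadic decomposition. For every $T$ it is at least $(1+T^2)^{-s}\sup_Ye_T$, and this is unbounded in $T$ if $s<(d+\kappa)/2$. The second part follows from Theorem \ref{thm:B}\ref{it:B1}.
\end{proof}

For split simple groups of Coxeter number at least $6$ we have $\kappa>N$, so the fourth moments of cusp forms are unbounded. For split $E_8$ the same holds for all moments of order $q>31/14$.

\appendix

\section{Two lemmas from reduction theory}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:high}]
Let $v$ span the line $\bigwedge^N\fu$ in $\bigwedge^N\fg$. The group $\bP$ preserves this line, $\bU$ fixes $v$, and $\mathbf A$ acts on $v$ by the weight $2\rho=\sum_\beta n_\beta\beta$. Choose a rational basis of $\mathbf A$-weight vectors. Let $\|\cdot\|$ be the adelic height, that is, the product of the local maximum norms in this basis. Non-zero rational vectors have height at least $1$, and elements of $C$ change heights by bounded factors. Hence
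\[
\|g^{-1}v\|\asymp T^{-2\rho(\eta)}\qquad\text{for }g\in\bU(\A)a_TC.
\]

Suppose that $g$ and $\gamma g$ both lie in $\bU(\A)a_TC$. By the Bruhat decomposition, $\gamma^{-1}\in\bU(\Q)s\bP(\Q)$ for some $s$ in the relative Weyl group. So $\gamma^{-1}v\in\bU(\Q)v'$, where $v'$ is a non-zero rational vector of weight $s(2\rho)$. For every $u\in\bU(\A)$, the component of $uv'$ of this weight is again $v'$. Therefore
\[
T^{-2\rho(\eta)}\gg\|g^{-1}\gamma^{-1}v\|\gg T^{-(s(2\rho))(\eta)}.
\]
If $s\neq1$, then $2\rho-s(2\rho)$ is a non-zero sum of positive roots, and the inequality fails for large $T$.

Thus $\gamma\in\bU(\Q)m$ with $m\in\bM(\Q)$. Since $m$ commutes with $a_T$, we get $m\in\bU(\A)CC^{-1}$. So $m$ lies in the projection to $\bM(\A)$ of the compact set $CC^{-1}\cap\bP(\A)$. This projection contains only finitely many rational points.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:short}]
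The quantity to be bounded depends only on $\Gamma_Ux$. After enlarging $\omega$ we may assume that $x=qa\,o$ with $q\in\omega$.

The ball of radius $2$ about $o$ lies in $\omega_1o$ for some compact $\omega_1\subset\bP(\R)$. Since $a$ normalizes $U$ and centralizes $M$, the ball of radius $2$ about $x$ lies in $\Gamma_U\mathfrak S'o$ for a fixed Siegel set $\mathfrak S'$. So the elements $\gamma$ being counted lie in $O(1)$ cosets $\Gamma_U\gamma_0$. If $\gamma$ and $u\gamma$ are both counted, with $u\in\Gamma_U$, then $\dist(x,ux)\leq4/R$. It suffices to count such $u$.

The orbit map $U\to X$ at $o$ is a proper embedding. Hence
\[
\|\Ad(a^{-1})\Ad(q^{-1})\log u\|\ll1/R.
\]
In other words, $\Ad(q^{-1})\log u$ lies in a box whose sides in the root space of $\beta$ have length $O(\beta(a)/R)$. The set $\log\Gamma_U$ is contained in a lattice of $\fu\otimes\R$. The images of this lattice under $\Ad(q^{-1})$, $q\in\omega$, are uniformly discrete. The box therefore contains $O(n_R(a))$ points of any one of them.
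\end{proof}

\end{document}
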